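# The Figà-Talamanca–Herz algebra determines the group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every $1<p<\infty$ the Banach algebra $A_p(G)$ determines the locally compact group $G$. An algebra isomorphism $A_p(G)\to A_p(H)$ of norm less than $1+c/\max(p,p')$ already forces $G\cong H$. Here $c>0$ is an absolute constant, and the dependence on $p$ is optimal. We also classify the contractive homomorphisms $A_p(G)\to B_p(H)$. By a separate argument, we show that $A_p(G)$ is amenable if and only if $G$ has an abelian subgroup of finite index.

## 1. Introduction

Throughout, $G$ and $H$ are locally compact groups and $1<p,q<\infty$. We write $p'$ for the conjugate exponent, $p^*=\max(p,p')$ and $\bar p=\min(p,p')$.

Let $\lambda_p$ be the left regular representation on $L^p(G)$. The Figà-Talamanca–Herz algebra $A_p(G)$ consists of the functions
$$u(g)=\sum_n\langle\lambda_p(g)\xi_n,\eta_n\rangle,\qquad \sum_n\|\xi_n\|_p\|\eta_n\|_{p'}<\infty .$$
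Its norm is the infimum of the last sum, and its product is pointwise. Runde's algebra $B_p(G)$ [Ru1] is defined in the same way, using all strongly continuous isometric representations on quotients of subspaces of $L^p$-spaces. For $p=2$ these are the Fourier and Fourier–Stieltjes algebras $A(G)$ and $B(G)$. Some authors interchange $p$ and $p'$, which does not affect our statements.

### Previous results

Walter [W] proved that each of $A(G)$ and $B(G)$, up to isometric isomorphism, determines $G$. Pham [P] classified the contractive homomorphisms $A(G)\to B(H)$. Kuznetsova and Roydor [KR] extended Walter's theorem to isomorphisms with $\|\Phi\|\|\Phi^{-1}\|<1+\varepsilon_0$, for a non-explicit $\varepsilon_0$, and to isomorphisms of small completely bounded norm.

For $p\ne2$, Roydor [Ro] records as an open question whether $A_p(G)$ determines $G$. He proved that it does when $A_p(G)$ is also given its $p$-operator space structure. For $1<p\le 2$, his hypothesis is an isomorphism of $p$-completely bounded norm less than $(2^{p-2}+1/2)^{1/p}$. Gardella and Thiel [GT] solved the analogous problem for algebras of convolution operators, where the product is convolution.

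Forrest and Runde [FR] proved that $A(G)$ is amenable exactly when $G$ has an abelian subgroup of finite index. For $p\neq2$, the best general results known to me are that amenability of $A_p(G)$ forces $G$ to be amenable [H2], and that $A_p(G)$ is $1$-amenable exactly when $G$ is abelian [Ru2].

### New results

All norms of maps below are ordinary operator norms.

**Theorem 1.** There is an absolute constant $c>0$ with the following property. Let $\Phi$ be an algebra isomorphism $A_p(G)\to A_p(H)$ or $B_p(G)\to B_p(H)$ with $\|\Phi\|<1+c/p^*$. Then
$$\Phi u(h)=u(g_0\tau(h))$$
for some $g_0\in G$ and some topological isomorphism or anti-isomorphism $\tau:H\to G$. In particular, $G\cong H$ as topological groups.

For $p=2$ the hypothesis $\|\Phi\|\le1+1/4000$ suffices. For every $p$ there are non-isomorphic groups with an algebra isomorphism $A_p(G)\to A_p(H)$ of norm at most $1+2/p^*$.

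This answers the question in [Ro]. It also improves on [KR] for $p=2$, since the bound is explicit and nothing is assumed about $\|\Phi^{-1}\|$.

Let $Y\subset H$ be a coset of a subgroup. A map $\alpha:Y\to G$ is *affine* if $\alpha(xy^{-1}z)=\alpha(x)\alpha(y)^{-1}\alpha(z)$, and *anti-affine* if $\alpha(xy^{-1}z)=\alpha(z)\alpha(y)^{-1}\alpha(x)$. Equivalently, for one (and then every) $h_0\in Y$, the map $k\mapsto\alpha(h_0)^{-1}\alpha(h_0k)$ is a homomorphism, respectively an anti-homomorphism.

We call $\Phi:A_p(G)\to B_q(H)$ *affine* or *anti-affine* if there are an open coset $Y$ and a continuous map $\alpha$ of that type such that $\Phi u=u\circ\alpha$ on $Y$ and $\Phi u=0$ off $Y$. For $p\ne2$ put
$$\delta(p,q)=\frac17\Big(\frac{\bar q-1}{8}\Big)^{\bar p/(2-\bar p)} .$$

**Theorem 2.** Let $\Phi:A_p(G)\to B_q(H)$ be a nonzero algebra homomorphism.

(a) Suppose $p\ne2$ and $\|\Phi\|<1+\delta(p,q)$. Then $\Phi$ is affine if $(p-2)(q-2)\ge0$, and anti-affine otherwise.

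(b) If $q=p$ and $\|\Phi\|<1+c/p^*$, then $\Phi$ is affine or anti-affine. For $p=q=2$ it suffices that $\|\Phi\|\le1+1/4000$.

(c) If $q=p\neq2$, then $\Phi$ is contractive if and only if it is affine.

**Corollary 3.** The algebras $A_p(G)$ and $A_q(H)$ are isometrically isomorphic if and only if $G\cong H$ and either $q\in\{p,p'\}$ or $G$ is trivial.

**Theorem 4.** For each $p$, the Banach algebra $A_p(G)$ is amenable if and only if $G$ has an abelian subgroup of finite index.

### Method

The proof of Theorems 1 and 2 follows the scheme by which Geroldinger and Oh [GO] recover a torsion group from its monoid of product-one sequences:

1. Show that the abstract isomorphism comes from a map $\psi$ of the underlying sets.
2. Test $\psi$ on short relations to obtain $\psi(ab)\in\{\psi(a)\psi(b),\psi(b)\psi(a)\}$.
3. Show that the order of the factors is the same for all pairs.

The last step goes back to Scott [S].

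Here the Gelfand spectrum replaces their divisor theory, and norm inequalities replace the product-one property. For $p<2$ the test has four terms. For small $s$, the operator $e+b+s(g-gb)$ has norm $2+O(|s|^2)$. If $\psi$ breaks the relation among these four terms, a suitably twisted image has norm at least $2+\mathrm{const}\cdot|s|^p$.

This test even detects the order of the factors, but it degenerates as $p\to2$. Near $p=2$ we use a second test, which cannot detect the order, followed by step 3. Theorem 4 uses a different method and is proved in Section 6.

## 2. From homomorphisms to maps of groups

We use the following standard facts [H1, H2, Ru1].

- $A_p(G)$ is a regular Banach algebra whose characters are the evaluations at points of $G$.
- $B_p(G)$ is a Banach algebra of continuous functions, and it contains $A_p(G)$ contractively as an ideal.
- The *reflection* $\check u(g)=u(g^{-1})$ gives isometric isomorphisms $A_p(G)\to A_{p'}(G)$ and $B_p(G)\to B_{p'}(G)$. This is seen by passing to dual representations.

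Composing a homomorphism with one reflection interchanges "affine" and "anti-affine". So we may assume $p,q\le2$ in the proof of Theorem 2.

For $0<\beta\le1$, call a complex Banach space *$\beta$-convex* if
$$\|x+y\|^2+\beta\|x-y\|^2\le2\|x\|^2+2\|y\|^2\quad\text{for all }x,y. \tag{1}$$
A change of variables gives the equivalent form
$$2\|x\|^2+2\beta\|y\|^2\le\|x+y\|^2+\|x-y\|^2. \tag{2}$$
For $1<q\le2$, every $L^q$-space is $(q-1)$-convex [BCL]. Inequality (1) passes to subspaces. It passes to quotients by lifting $x$ and $y$ with almost the same norms.

For any group $\Gamma$, let $\ell^1(\Gamma)$ be the convolution $*$-algebra of the underlying discrete group. We identify group elements with point masses, so the identity $e$ is the unit. For $T\in\ell^1(\Gamma)$ define:

- $\|T\|_{(p)}$, the norm of left convolution by $T$ on $\ell^p(\Gamma)$;
- $N_\beta(T)$, the supremum of $\|\pi(T)\|$ over all isometric representations $\pi$ of $\Gamma$ on $\beta$-convex spaces.

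Both are at most $\|T\|_1$. For $T\in\ell^1(G)$ we have
$$\|T\|_{(p)}\le\|\lambda_p(T)\|=\sup\Big\{\Big|\sum_gT(g)u(g)\Big|:\|u\|_{A_p(G)}\le1\Big\}. \tag{3}$$
The equality follows from the definition of $A_p(G)$. For the inequality, it suffices to consider finitely supported $T$ and $\xi\in\ell^p(G)$. Apply $\lambda_p(T)$ to $\sum_g\xi(g)1_{gU}$, where $U$ is a compact neighbourhood of $e$ so small that the finitely many translates involved are disjoint.

**Lemma 5.** Let $q\le2$, and let $\Phi:A_p(G)\to B_q(H)$ be a nonzero homomorphism. Put $K=\|\Phi\|$ and $\beta=q-1$. There are $h_0\in H$, $g_0\in G$, an open set $\Omega\ni e$ in $H$, and a continuous map $\psi:\Omega\to G$ with $\psi(e)=e$, such that
$$\Phi u(h_0k)=\begin{cases}u(g_0\psi(k)),&k\in\Omega,\\0,&k\notin\Omega.\end{cases}$$
Set $\psi=0$ off $\Omega$, and extend $\psi$ to a linear contraction $\ell^1(H)\to\ell^1(G)$. Then
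$$\|\psi(T)\|_{(p)}\le K\,N_\beta(T)\qquad(T\in\ell^1(H)). \tag{4}$$

*Proof.* For each $h$, the functional $u\mapsto\Phi u(h)$ is either zero or evaluation at a point $\alpha(h)\in G$. The set $Y$ on which it is nonzero is open and nonempty.

Let $W$ be a neighbourhood of $\alpha(h)$, and choose $u$ supported in $W$ with $u(\alpha(h))\neq0$. Then $\{\Phi u\ne0\}$ is a neighbourhood of $h$ that $\alpha$ maps into $W$. So $\alpha$ is continuous.

Choose $h_0\in Y$, and put $g_0=\alpha(h_0)$, $\Omega=h_0^{-1}Y$ and $\psi(k)=g_0^{-1}\alpha(h_0k)$. Left translations are isometric on both algebras, so to prove (4) we may assume $h_0=e$ and $g_0=e$. Then
$$\Big|\sum_g\psi(T)(g)u(g)\Big|=\Big|\sum_hT(h)\Phi u(h)\Big|\le N_\beta(T)\|\Phi u\|_{B_q(H)} .$$
Now apply (3). ∎

It remains to show that (4), with $K$ close to $1$, forces $\Omega$ to be a subgroup and $\psi|_\Omega$ to be a homomorphism or an anti-homomorphism.

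## 3. The four-term test

**Proposition 6.** Let $1<p<2$ and $1<q\le2$. If (4) holds with $\beta=q-1$ and $K<1+\delta(p,q)$, then $\Omega$ is a subgroup and $\psi|_\Omega$ is a homomorphism.

*Proof.* We show that
$$\psi(gb)=\psi(g)\psi(b)\qquad(g\in H,\ b\in\Omega). \tag{5}$$
This suffices: it shows that $\Omega$ is closed under products and, with $g=b^{-1}$, under inverses.

*Upper bound.* For $\zeta,s\in\mathbb C$ with $|\zeta|=1$, put
$$T=e+\zeta b+s(g-\zeta gb).$$
Let $\pi$ be an isometric representation on a $\beta$-convex space, and let $\xi$ be a unit vector. By (1), the numbers $X_\pm=\|\xi\pm\zeta\pi(b)\xi\|$ satisfy $X_+^2+\beta X_-^2\le4$. Also $\|\pi(T)\xi\|\le X_++|s|X_-$. The Cauchy–Schwarz inequality gives
$$N_\beta(T)\le2\,(1+|s|^2/\beta)^{1/2}. \tag{6}$$

*Lower bound.* Put $x=\psi(g)$, $y=\psi(b)$ and $z=\psi(gb)$. Thus $y\in G$ and $x,z\in G\cup\{0\}$. Suppose that $z\ne xy$.

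Let $L$ be the cyclic group generated by $y$, regarded as discrete. Let $\chi$ be a character of $L$, to be chosen below, and take $\zeta=\overline{\chi(y)}$. Put $F_n=L$ if $L$ is finite, and $F_n=\{y^j:0\le j<n\}$ otherwise. The unit vectors
$$v_n=|F_n|^{-1/p}\sum_{l\in F_n}\overline{\chi(l)}\,l\in\ell^p(G)$$
satisfy $lv_n=\chi(l)v_n+o(1)$ for each $l\in L$. Hence
$$\psi(T)v_n=2v_n+sw_n+o(1),\qquad\text{where } w_n=xv_n-\zeta zv_n .$$

We can choose $\chi$ so that $\liminf\|w_n\|_p\ge1$. There are three cases.

- Exactly one of $x,z$ is $0$. Then $\|w_n\|_p=1$ for every $\chi$.
- Both lie in $G$ and $xL\ne zL$. Then the two terms of $w_n$ have disjoint supports, and $\|w_n\|_p=2^{1/p}$.
- Both lie in $G$ and $z=xyl$ with $l\in L\setminus\{e\}$. Then $w_n=(1-\chi(l))xv_n+o(1)$. As $\chi$ varies, $\chi(l)$ runs through a nontrivial subgroup of the circle, so we can arrange $|1-\chi(l)|\ge1$.

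Each of $xv_n$ and $zv_n$ either vanishes on $L$, or equals a fixed multiple of $v_n$ up to $o(1)$. Therefore
$$w_n=\mu v_n+w_n'+o(1),$$
where $\mu\in\mathbb C$ is fixed and $w_n'$ vanishes on $L$. Given $t>0$, choose $s$ with $|s|=2t$ and $s\mu\ge0$. Then
$$\|\psi(T)v_n\|_p^p=(2+2t|\mu|)^p+(2t)^p\|w_n'\|_p^p+o(1)\ge2^p+(2t)^p\|w_n\|_p^p+o(1).$$
It follows that $\|\psi(T)\|_{(p)}\ge2(1+t^p)^{1/p}$.

*Comparison.* Take $t=(\beta/8)^{1/(2-p)}\le 1$, so that $4t^2/\beta=t^p/2$. By (4) and (6),
$$K^2\ge\frac{(1+t^p)^{2/p}}{1+t^p/2}\ge\frac{1+t^p}{1+t^p/2}\ge1+\frac{t^p}3\ge\Big(1+\frac{t^p}7\Big)^2 .$$
Since $t^p/7=\delta(p,q)$, this contradicts the hypothesis. So (5) holds. ∎

## 4. A test that is uniform near $p=2$

The target of this section is a Jordan identity, as in the work on $p=2$ in [W, KR]. We obtain it from a quantitative version of the classical argument based on Kadison's Schwarz inequality.

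For a group element $h$ put
$$D_1(h)=h-h^{-1},\qquad D_2(h)=i(h+h^{-1}).$$
We call these elements *elementary*. They are skew-adjoint and have $\ell^1$-norm at most $2$. They satisfy
$$D_1(h)^2+D_2(h)^2=-4e,\qquad D_1(h)-iD_2(h)=2h. \tag{7}$$

**Lemma 7.** If $D',D''$ are elementary and $t',t''\in\mathbb R$, then
$$N_\beta\big(\exp(t'D'+t''D'')\big)\le\exp\big(3(1-\beta)(|t'|+|t''|)\big).$$

*Proof.* Let $x$ be a unit vector in a $\beta$-convex space, and let $f$ be a functional with $\|f\|=f(x)=1$. By (2), the function $t\mapsto\|x+tw\|^2-\beta t^2\|w\|^2$ is convex. Its right derivative at $0$ is at least $2\operatorname{Re}f(w)$. Hence
$$\|x+w\|^2\ge1+2\operatorname{Re}f(w)+\beta\|w\|^2. \tag{8}$$

Let $V$ be an invertible isometry and put $y=Vx$. Apply (8) with $w=y-x$. Then apply it to the pair $(y,f\circ V^{-1})$ with $w=-x-y$. This gives
$$2-2\operatorname{Re}f(Vx)\ge\beta\|x-y\|^2,\qquad 2+2\operatorname{Re}f(V^{-1}x)\ge\beta\|x+y\|^2 .$$
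Adding these and using (2), we get
$$\operatorname{Re}f\big((V-V^{-1})x\big)\le2-\beta(1+\beta)\le3(1-\beta).$$
Replacing $V$ by $V^{-1}$ gives the same bound for the absolute value of the left side.

In an isometric representation $\pi$, an elementary element acts as $V-V^{-1}$, with $V=\pi(h)$ or $V=i\pi(h)$. The lemma now follows from the standard numerical range estimate [BD]
$$\|\exp S\|\le\exp\sup\{\operatorname{Re}f(Sx):\|x\|=\|f\|=f(x)=1\}.\qquad∎$$

A *probe* is a functional on $\ell^1(G)$ of one of the forms
$$\omega(S)=S(e),\qquad \omega(S)=S(e)+\tfrac12\big(\bar\zeta S(g)+\zeta S(g^{-1})\big)\quad(g\ne e,\ |\zeta|=1).$$
The second equals $\frac12\langle S\xi,\bar\xi\rangle$ for $\xi=e+\zeta g$. So every probe satisfies
$$|\omega(S)|\le\|S\|_{(p)},\qquad\omega(e)=1,\qquad\omega(S^*)=\overline{\omega(S)}.$$
We use the following observation.

> $(*)$ If $S=S^*$ has coefficients in $\mathbb Z[i]$ and $|\omega(S)|<1$ for every probe $\omega$, then $S=0$.

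Indeed, the first probe gives $S(e)=0$, and the others then give $|S(g)|<1$ for all $g\ne e$.

**Proposition 8.** Let $1<p\le2$. Suppose (4) holds with $\beta=p-1$ and $K\exp(2-p)\le1+1/4000$. Then $\Omega$ is a subgroup, and
$$\psi(hk)+\psi(kh)=\psi(h)\psi(k)+\psi(k)\psi(h)\qquad(h,k\in\Omega). \tag{9}$$

*Proof.* Throughout, $\omega$ denotes an arbitrary probe.

*Step 1: inverses.* Let $D\in\ell^1(H)$ be elementary and let $t=\pm1/10$. By (4) and Lemma 7, $|\omega(\psi(\exp tD))|\le1+1/4000$. Also
$$\|\exp(tD)-e-tD\|_1\le\exp(0.2)-1.2<0.022 .$$
Using both signs of $t$, we obtain $|\operatorname{Re}\omega(\psi(D))|<1/4$. By $(*)$, $\psi(D)+\psi(D)^*=0$.

By (7), elementary elements span the finitely supported functions. So $\psi$ preserves the involution. In particular $\Omega^{-1}=\Omega$, and $\psi(D_j(h))=D_j(\psi(h))$ for $h\in\Omega$.

*Step 2: a one-sided estimate.* Define the symmetric bilinear map
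$$Q(S,T)=\psi(ST+TS)-\psi(S)\psi(T)-\psi(T)\psi(S).$$
Let $D',D''$ be elementary elements built from points of $\Omega$. By Step 1, $Q(D',D'')$ is self-adjoint. Its coefficients lie in $\mathbb Z[i]$.

Let $D=t'D'+t''D''$, with real coefficients satisfying $|t'|+|t''|=1/12$. Put $E=\psi(D)$ and
$$F=\tfrac12\big[\exp(-E)\,\psi(\exp D)+\exp(E)\,\psi(\exp(-D))\big].$$
Lemma 7 applies to $D$. It also applies to $E$ acting on the $\beta$-convex space $\ell^p(G)$. Together with (4), this gives
$$\|F\|_{(p)}\le K\exp\big((2-p)/2\big)\le1+1/4000.$$

Expand $F$ in a power series. The terms of odd degree cancel, and the term of degree two is $\frac12(\psi(D^2)-E^2)=\frac14Q(D,D)$. Since $\|D\|_1,\|E\|_1\le1/6$,
$$\big\|F-e-\tfrac14Q(D,D)\big\|_1\le\cosh(1/3)-1-1/18<0.00052 .$$
Consequently
$$\omega(Q(D,D))\le4\,(0.00025+0.00052)<1/300. \tag{10}$$

*Step 3: squares.* Let $h\in\Omega$, and put $Q_j=Q(D_j(h),D_j(h))$. Taking $D=D_j(h)/12$ in (10) gives $\omega(Q_j)<1$ for $j=1,2$. By (7), applied to $h$ and to $\psi(h)$, we have $Q_1+Q_2=0$. Hence $|\omega(Q_j)|<1$, and $Q_j=0$ by $(*)$.

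*Step 4: products.* Take $D=(D'\pm D'')/24$. By Step 3, $Q(D,D)=\pm Q(D',D'')/288$. So (10) gives $|\omega(Q(D',D''))|<1$, and $Q(D',D'')=0$ by $(*)$.

By (7) and bilinearity, $Q(h,k)=0$ for all $h,k\in\Omega$. This is (9). Its right side has $\ell^1$-norm $2$, so $\psi(hk)\ne0$. Thus $\Omega$ is a subgroup. ∎

The next lemma is a case of Scott's theorem [S], and it corresponds to assertions A5–A8 of [GO]. The Jordan identity allows a short proof.

**Lemma 9.** A map $\psi:\Omega\to G$ between groups that satisfies (9) and $\psi(e)=e$ is a homomorphism or an anti-homomorphism.

*Proof.* Write $A,B,C$ for the images of $a,b,c\in\Omega$. By (9), $\{\psi(ab),\psi(ba)\}=\{AB,BA\}$. In particular $\psi(a^{-1})=A^{-1}$.

The linear extension of $\psi$ preserves the product $x\circ y=xy+yx$. Since
$$2xyx=x\circ(x\circ y)-\tfrac12(x\circ x)\circ y,$$
it also preserves $xyx$. Taking $x=a$, and then polarizing, gives
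$$\psi(aba)=ABA,\qquad\psi(bac)+\psi(cab)=BAC+CAB.$$

Define
$$\Omega_+=\{a:\psi(ab)=AB\text{ for all }b\},\qquad\Omega_-=\{a:\psi(ab)=BA\text{ for all }b\}.$$
Both sets contain $e$ and are closed under products. Writing $b=a(a^{-1}b)$ shows that both are closed under inverses. A group is never the union of two proper subgroups, so it suffices to prove $\Omega=\Omega_+\cup\Omega_-$.

Suppose $a$ lies in neither set. Then there are $b,c$ with
$$\psi(ab)=AB\ne BA=\psi(ba),\qquad\psi(ac)=CA\ne AC.$$
The triple identity and the factorizations $(ba)c=b(ac)$ show that $\psi(bac)$ lies in each of the sets
$$\{BAC,CAB\},\qquad\{BAC,CBA\},\qquad\{BCA,CAB\}.$$
Since $CAB\ne CBA$ and $BAC\ne BCA$, it follows that
$$BAC=CAB. \tag{11}$$

Next, the factorizations $(aba)c=(ab)(ac)$ give
$$\psi(abac)\in\{ABAC,CABA\}\cap\{ABCA,CAAB\}.$$
Each of the four possible equalities is contradictory:

- $ABAC=ABCA$ gives $AC=CA$.
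- $CABA=CAAB$ gives $AB=BA$.
- $ABAC=CAAB$ and (11) give $ACAB=CAAB$, so $AC=CA$.
- $CABA=ABCA$ and (11) give $BACA=ABCA$, so $AB=BA$. ∎

## 5. Proofs of Theorems 1 and 2 and Corollary 3

**Proof of Theorem 2.** By reflection we may assume $p,q\le2$. Part (a) follows from Lemma 5 and Proposition 6.

For (b), Lemma 5, Proposition 8 and Lemma 9 cover the case $p=2$, $\|\Phi\|\le1+1/4000$. They also cover the range $2-10^{-4}\le p\le2$, $\|\Phi\|\le1+10^{-4}$. On the remaining interval $1<p\le2-10^{-4}$, the function
$$\frac{\delta(p,p)}{p-1}=\frac1{56}\Big(\frac{p-1}8\Big)^{2(p-1)/(2-p)}$$
is positive and continuous, and it tends to $1/56$ as $p\to1$. So it has a positive lower bound $c_0$. Since $1/p^*\le p-1$, part (a) applies on this interval if we take $c=\min(c_0,10^{-4})$.

In (c), a contractive homomorphism is affine by (a). The converse is routine (compare [AS]). Let $\tau:\Omega\to G$ be a continuous homomorphism on an open subgroup of $H$. Induce $\lambda_p\circ\tau$ to a representation of $H$ on the $L^p$-space $\ell^p(H/\Omega;L^p(G))$. Vectors supported on the trivial coset show that $u\circ\tau$, extended by zero, has $B_p(H)$-norm at most $\|u\|_{A_p(G)}$. The general affine case follows by translation. ∎

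**Lemma 10.** Let $\Phi$ be an algebra isomorphism $A_p(G)\to A_q(H)$ or $B_p(G)\to B_q(H)$. Suppose its restriction to $A_p(G)$ is affine or anti-affine, given by $\alpha:Y\to G$. Then $Y=H$, the map $\alpha$ is a homeomorphism onto $G$, and $\Phi w=w\circ\alpha$ for every $w$ in the domain of $\Phi$.

*Proof.* For $h\in Y$, choose $u\in A_p(G)$ with $u(\alpha(h))=1$. Since $wu\in A_p(G)$, we get $\Phi w(h)=\Phi(wu)(h)=w(\alpha(h))$.

The range of $\Phi$ separates points, so $\alpha$ is injective. Since $\Phi$ is injective and $A_p(G)$ is regular, $\alpha(Y)$ is dense in $G$.

Let $W\subset Y$ be a compact neighbourhood of a point $h\in Y$. Choose $v\in A_q(H)$ supported in $W$ with $v(h)=1$, and put $w=\Phi^{-1}v$. The open set $O=\{w\ne0\}$ contains $\alpha(h)$, and $O\cap\alpha(Y)\subset\alpha(W)$. Since $\alpha(Y)$ is dense and $\alpha(W)$ is compact, $O\subset\alpha(W)$. So $\alpha$ is an open map.

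Thus $\alpha(Y)$ is a dense open coset, and hence equals $G$. If $v\in A_q(H)$ is supported in the open set $H\setminus Y$, then $\Phi^{-1}v$ vanishes on $\alpha(Y)=G$, so $v=0$. By regularity, $Y=H$. ∎

**Proof of Theorem 1.** The map $\Phi$ induces a nonzero homomorphism $A_p(G)\to B_p(H)$ of norm at most $\|\Phi\|$. Theorem 2(b) and Lemma 10 give the stated form. An anti-isomorphism composed with inversion is an isomorphism, so $G\cong H$ in either case.

For the last assertion, let $\Gamma$ be a group of order $4$. The formula $u(g)=\langle\lambda_p(g)1_{\{e\}},u\rangle$ gives $\|u\|_{A_p(\Gamma)}\le\|u\|_{p'}$. By reflection, also $\|u\|_{A_p(\Gamma)}\le\|u\|_p$. Hence
$$\|u\|_\infty\le\|u\|_{A_p(\Gamma)}\le4^{1/p^*}\|u\|_\infty .$$
So any bijection between $\mathbb Z/4$ and $(\mathbb Z/2)^2$ induces an algebra isomorphism of norm at most $4^{1/p^*}\le1+2/p^*$. ∎

**Proof of Corollary 3.** Sufficiency is clear, using reflection when $q=p'$. For necessity we may assume $p\le q\le2$. The case $p=q$ follows from Theorem 1.

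Let $p<q$. By Theorem 2(a) and Lemma 10, the isomorphism comes from an affine homeomorphism. So $G\cong H$, and the identity map $A_p(G)\to A_q(G)$ is a surjective isometry. By (3), $\|\lambda_p(T)\|=\|\lambda_q(T)\|$ for all $T\in\ell^1(G)$. Riesz–Thorin interpolation between $p$ and $2$ then gives $\|\lambda_p(T)\|\le\|\lambda_2(T)\|$.

Suppose there is $g\ne e$ in $G$. For real $t$, the element $T=\exp(tD_2(g))$ is unitary, so
$$\|T\|_p\le\|T\|_{(p)}\le\|\lambda_p(T)\|\le1=\|T\|_2 .$$
Since $p<2$, this forces $T$ to have only one nonzero coefficient. But $T(e)$ and $T(g)$ are both nonzero for small $t\ne0$. Hence $G$ is trivial. ∎

## 6. Amenability

We first approximate $A_p(G)$ uniformly by $A(G)$, using the level-set decomposition familiar from real interpolation.

**Lemma 11.** For every $\varepsilon>0$ there is $R$ such that each $u$ in the unit ball of $A_p(G)$ can be written as $u=a+b$, with $\|a\|_{A(G)}\le R$ and $\|b\|_\infty\le\varepsilon$.

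*Proof.* After adjusting the constants, it suffices to treat $u=\langle\lambda_p(\cdot)\xi,\eta\rangle$ with $\|\xi\|_p=\|\eta\|_{p'}=1$. For $j,k\in\mathbb Z$ put
$$\xi_j=\xi\,1_{\{2^j\le|\xi|^p<2^{j+1}\}},\qquad\eta_k=\eta\,1_{\{2^k\le|\eta|^{p'}<2^{k+1}\}}.$$
Let $x_j=\|\xi_j\|_p^p$ and $y_k=\|\eta_k\|_{p'}^{p'}$, so that $\sum x_j=\sum y_k=1$. The sets where $\xi_j$ and $\eta_k$ are nonzero have measures at most $2^{-j}x_j$ and $2^{-k}y_k$. Therefore, for $1<r<\infty$,
$$\|\xi_j\|_r\|\eta_k\|_{r'}\le2\cdot2^{(j-k)(1/p-1/r)}x_j^{1/r}y_k^{1/r'} .$$

Put $u_n=\sum_{j-k=n}\langle\lambda_p(\cdot)\xi_j,\eta_k\rangle$. Then $u=\sum_{n\in\mathbb Z}u_n$ pointwise, and Hölder's inequality gives
$$\|u_n\|_\infty\le\|u_n\|_{A_r(G)}\le2\cdot2^{n(1/p-1/r)}.$$
Letting $r\to1$ or $r\to\infty$ gives $\|u_n\|_\infty\le2\cdot2^{-|n|/p^*}$. Taking $r=2$ gives $\|u_n\|_{A(G)}\le2\cdot2^{|n|/2}$. Now take $a=\sum_{|n|\le N}u_n$, with $N$ large depending only on $p$ and $\varepsilon$. ∎

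**Proof of Theorem 4.** Sufficiency is known. If $G$ has an abelian subgroup of finite index, then $A(G)$ is amenable [LLW]. Since $G$ is amenable, $A(G)$ embeds continuously and densely in $A_p(G)$ [H1]. So $A_p(G)$ is amenable.

Conversely, suppose $A_p(G)$ is amenable. It then has a bounded approximate identity, so $G$ is amenable [H2]. By Reiter's condition there is a net of probability densities $\varphi_j\in C_c(G)$ with
$$\|\varphi_j(s\,\cdot)-\varphi_j\|_1\to0\qquad(s\in G).$$

Let $\Gamma$ be $G$ with the discrete topology. Write $\|\cdot\|_*$ for the norm of the full group $C^*$-algebra $C^*(\Gamma)$. Let $\|T\|_{[d]}$ be the supremum of $\|\pi(T)\|$ over the unitary representations of $\Gamma$ of dimension at most $d$. We will bound the canonical trace in terms of $\|\cdot\|_{[d]}$, up to a small error. The averaging below is modelled on Johnson's treatment of compact groups [J2].

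Fix a finitely supported $T\in\ell^1(\Gamma)$. For bounded continuous $u$ define the seminorm
$$|u|_j=\Big(\int_G\Big|\sum_sT(s)u(sx)\Big|^2\varphi_j(x)\,dx\Big)^{1/2}.$$

*Step 1: averaging the diagonal.* By [J1], there is a net $(m_\nu)$ in the projective tensor product $A_p(G)\hat\otimes A_p(G)$, bounded by some $M$, such that
$$u\cdot m_\nu-m_\nu\cdot u\to0,\qquad u\,\Delta(m_\nu)\to u\qquad(u\in A_p(G)).$$
Here $\Delta$ is the multiplication map. Regard $m_\nu$ as a function on $G\times G$. By regularity, $m_\nu\to1$ uniformly on compact subsets of the diagonal, and $m_\nu\to0$ uniformly on compact subsets of its complement. Hence, for each $j$,
$$T(e)=\lim_\nu\int_G\sum_sT(s)\,m_\nu(sx,x)\,\varphi_j(x)\,dx .$$
With $u\otimes v$ in place of $m_\nu$, the integral has modulus at most $|u|_j\|v\|_\infty$. Therefore
$$|T(e)|\le M\sup\{|u|_j:\|u\|_{A_p(G)}\le1\}. \tag{12}$$

*Step 2: bounded functions.* On $L^2(G)$, the operator $f\mapsto\sum_sT(s)f(s\,\cdot)$ is the transpose of $\lambda_2(T)$. So its norm is at most $\|T\|_*$. Applying it to $f=b\sqrt{\varphi_j}$ gives
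$$|b|_j\le\|b\|_\infty\Big(\|T\|_*+\sum_s|T(s)|\,\|\varphi_j(s\,\cdot)-\varphi_j\|_1^{1/2}\Big). \tag{13}$$
The last sum tends to $0$ along the net.

*Step 3: functions in $A(G)$.* Let $\sigma_j$ be the supremum of $|a|_j$ over the unit ball of $A(G)$. Let $\mathcal U$ be an ultrafilter containing all tails of the index set. We claim that, for every $d\ge1$,
$$\lim_{\mathcal U}\sigma_j\le2\big(\|T\|_{[d]}+d^{-1/2}\|T\|_*\big). \tag{14}$$

Choose unit vectors $\xi_j,\eta_j\in L^2(G)$ such that $a_j=(\lambda_2(\cdot)\xi_j\mid\eta_j)$ satisfies $|a_j|_j\ge\sigma_j/2$. Define a positive operator $\rho_j$, of trace at most $1$, by
$$(\rho_j\eta\mid\eta)=\int_G|(\lambda_2(x)\xi_j\mid\eta)|^2\varphi_j(x)\,dx .$$
Then
$$|a_j|_j^2\le\|\lambda_2(T)\rho_j\lambda_2(T)^*\|,\qquad\|\lambda_2(s)\rho_j\lambda_2(s)^*-\rho_j\|\le\|\varphi_j(s^{-1}\cdot)-\varphi_j\|_1\to0 .$$

On the Hilbert space ultrapower of $L^2(G)$, the representation $\lambda_2$ induces a unitary representation $\pi$ of $\Gamma$. The family $(\rho_j)$ induces a positive contraction $\rho$ that commutes with $\pi$.

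The trace bound shows that each $\rho_j$ is within $1/d$ in norm of an operator of rank at most $d$. The same is therefore true of $\rho$. So the spectral projection $P=1_{(1/d,\infty)}(\rho)$ has rank at most $d$. It commutes with $\pi$, and $\rho\le P+1/d$. Thus
$$\lim_{\mathcal U}|a_j|_j^2\le\|\pi(T)\rho\,\pi(T)^*\|\le\|T\|_{[d]}^2+\|T\|_*^2/d ,$$
which proves (14).

*Step 4: the trace.* Let $\operatorname{tr}$ be the canonical trace, so that $\operatorname{tr}(T)=T(e)$. Given $\varepsilon>0$, take $R$ from Lemma 11. Combining (12), (13) and (14), we obtain
$$|\operatorname{tr}(T)|\le2MR\,\|T\|_{[d]}+M\big(2Rd^{-1/2}+\varepsilon\big)\|T\|_* .$$
The constants do not depend on $T$, so the inequality extends to all of $C^*(\Gamma)$. Consider the closed ideal $I_d=\{T\in C^*(\Gamma):\|T\|_{[d]}=0\}$. Letting $d\to\infty$ and then $\varepsilon\to0$ shows that $\|\operatorname{tr}|_{I_d}\|\to0$.

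Let $\mathcal M$ be the group von Neumann algebra of $\Gamma$. The weak closure of the image of $I_d$ in $\mathcal M$ is $\mathcal Mz_d$, for a central projection $z_d$. By Kaplansky's density theorem,
$$\operatorname{tr}(z_d)\le\|\operatorname{tr}|_{I_d}\|\to0 .$$

By the Amitsur–Levitzki theorem, $C^*(\Gamma)/I_d$ satisfies the standard polynomial identity of degree $2d$. This identity is multilinear, so it passes to $\mathcal M(1-z_d)$. It fails in $M_{d+1}(\mathbb C)$, which embeds in every nonzero algebra of type II. So the central projection $z$ of the type II part of $\mathcal M$ satisfies $z\le z_d$ for every $d$.

The trace is faithful, so $z=0$, and the finite von Neumann algebra $\mathcal M$ is of type I. By Kaniuth's theorem [K], a discrete group whose group von Neumann algebra is of type I has an abelian subgroup of finite index. ∎
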